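\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rk}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{\bf Residually $p$ one-relator groups and a question of Serre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{minipage}{11cm}
\footnotesize {\it Abstract:} Let $\Gamma$ be a finitely generated one-relator group which is residually a finite $p$-group. We prove Lyndon's identity theorem for its pro-$p$-completion $G$, and we show that $G$ is coherent and has the same cohomology as $\Gamma$. If $\Gamma$ is torsion-free, then $G$ has cohomological dimension at most $2$ and satisfies the Freiheitssatz. This answers a question of Serre for these groups, with no condition on the initial form of the relator. We also prove the Serre--Gildenhuys alternative for a family of pro-$p$ relators which can be arbitrarily close to a $p$-th power. The question for an arbitrary pro-$p$ relator is not settled here.
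\end{minipage}

\section{Introduction}

Let $p$ be a prime number, $F$ a free pro-$p$-group of finite rank and $r\in F$. For a discrete group with one defining relation, Lyndon \cite{Ly} determined the relation module, and hence the cohomology. In particular, the cohomological dimension is at most $2$ unless the relator is a proper power. Serre \cite{Se1} asked whether these results extend to the pro-$p$-group $G=F/(r)$. Gildenhuys \cite{Gi} noticed that an element which is not a $p$-th power can have the same normal closure as one that is. Since then the question has taken the following form (cf.\ \cite{Ga}): does $\cd G>2$ imply that $G$ has a presentation $F/(v^p)$? It is not even known whether $\cd G\le 2$ whenever $G$ is torsion-free.

\medskip
The classical positive results depend on the initial form of $r$ in a filtration of $F$. Labute \cite{La} used central filtrations, Romanovskii \cite{Ro} the derived series, and G\"artner \cite{Ga} the Zassenhaus filtration. In each case the hypothesis excludes relators whose initial form is that of a $p$-th power. If $r$ is a finite word, one may also compare the cohomology of $G$ with that of the discrete group defined by $r$. Linnell and Schick \cite{LS} did so under a primitivity condition on the initial form; see \cite{Mi} for a recent homotopy theoretic treatment.

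\medskip
In this paper we replace the initial form by an invariant of characteristic zero, the growth of the $\Z_p$-rank of $U^\ab$ for open subgroups $U$ of $G$. One identity among the relations already forces this rank to exceed its expected value by a positive multiple of the index. Combined with L\"uck's approximation theorem, this answers Serre's question for all words which define a residually $p$ group. The same criterion applies to a family of pro-$p$ relators whose initial form may be a $p$-th power. Our results stop short of a general relator, for which we cannot bound the ranks.

\medskip
Several of the ideas have earlier counterparts. Our criterion is a pro-$p$ version of Hillman's $L^2$-criterion for asphericity \cite{Hi}; a different criterion for pro-$p$-groups of positive deficiency is given in \cite{HS}. The vanishing of the second $L^2$-Betti number was used by Jaikin-Zapirain and Morales \cite{JM} to study completions of two-dimensional groups and their cohomology, and by Jaikin-Zapirain and Linton \cite{JL} to prove that discrete one-relator groups are coherent. Section~\ref{sub} adapts the idea of the latter paper. The estimate in Proposition~\ref{stag} is a numerical form of Magnus' staggering argument.

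\section{Statement of results}

We write $\Gamma(p)$ for the pro-$p$-completion of a discrete group $\Gamma$, and we call $\Gamma$ {\it residually $p$} if $\Gamma\to\Gamma(p)$ is injective. Subgroups of pro-$p$-groups are understood to be closed. We denote the generator rank and the relation rank of a pro-$p$-group $H$ by $d(H)$ and $r(H)$. A pro-$p$-group is {\it coherent} if all its finitely generated subgroups are finitely presented.

\begin{theorem}\label{main}
Let $\Gamma=\langle x_1,\ldots,x_d\mid u^n\rangle$, where $d\ge2$, $n\geq 1$ and $u\neq1$ is a cyclically reduced word which is not a proper power. Assume that $\Gamma$ is residually $p$. Let $G=\Gamma(p)=F/R$ be the pro-$p$-group with the same presentation and let $C\subset G$ be the cyclic group of order $n$ generated by $u$.
\begin{enumerate}
\item[\rm (i)] The relation module $R^\ab$ is isomorphic to $\Z_p[[G/C]]$.
\item[\rm (ii)] The natural map $H^i(G,M)\to H^i(\Gamma,M)$ is bijective for all $i$ and all finite $p$-primary $G$-modules $M$.
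\item[\rm (iii)] $G$ is coherent.
\item[\rm (iv)] If $n=1$, then $\cd G\le2$. If, moreover, $x_d$ occurs in $u$, then $x_1,\ldots,x_{d-1}$ form a basis of a free pro-$p$ subgroup of $G$.
\end{enumerate}
\end{theorem}

\noindent
{\it Remarks.} 1. If $n>1$, then $n$ is a power of $p$. So either $\cd G\le2$ or the relator is a $p$-th power.\\
2. Some hypothesis on $\Gamma$ is necessary. The word $x^{2p}yx^{-p}y^{-1}$ is not a proper power, but the pro-$p$-group it defines is the free product of $\Z/p\Z$ and $\Z_p$.

\medskip
The torsion-free case extends to any number of relations. For a finite connected complex $X$, let $b_i^{(2)}(X)$ be the $i$-th $L^2$-Betti number of its universal covering.

\begin{theorem}\label{complex}
Let $X$ be a finite connected $2$-complex with $b_2^{(2)}(X)=0$ whose fundamental group $\Gamma$ is residually $p$, and put $G=\Gamma(p)$. Then $\cd G\le2$, the group $G$ is coherent, and the natural map
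\[
H^i(G,M)\longrightarrow H^i(X,M)
\]
is bijective for all $i$ and all finite $p$-primary $G$-modules $M$.
\end{theorem}

Both theorems come from a statement about pro-$p$-groups alone. Let $G=F/R$, where $F$ is free on $x_1,\ldots,x_d$ and $R$ is the normal closure of $r_1,\ldots,r_m$. For an open normal subgroup $U\subset G$ we put
\[
e(U)=\rk_{\Z_p}U^\ab-1-(d-m-1)(G:U).
\]
This number is non-negative, see (\ref{excess}). We call the presentation {\it tight} if for every $\varepsilon>0$ and every open subgroup $V$ there is an open normal subgroup $U$ of $G$ with $U\subset V$ and $e(U)\le\varepsilon\,(G:U)$.

\begin{theorem}\label{crit}
Assume that the presentation $G=F/R$ is tight.
\begin{enumerate}
\item[\rm (i)] $R^\ab$ is a free $\Z_p[[G]]$-module on $r_1,\ldots,r_m$. In particular, $\cd G\le2$.
\item[\rm (ii)] Every finitely generated subgroup $H\ne1$ of $G$ satisfies $r(H)\le d(H)-1$. In particular, $H$ is finitely presented and maps onto $\Z_p$.
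\end{enumerate}
\end{theorem}

In our last result the relator need not be a finite word.

\begin{theorem}\label{family}
Let $F$ be the free pro-$p$-group on $x,y$ and put $x_i=y^ixy^{-i}$. Let $c$ be an element of the free pro-$p$-group $T$ on $t_1,\ldots,t_l$, let $q>1$ be a power of $p$, and put
\[
r=x^q\,c(x_1,\ldots,x_l)^{-1},\qquad G=F/(r).
\]
\begin{enumerate}
\item[\rm (i)] If $x$ has infinite order in $G$, then the presentation is tight. Hence $\cd G\le2$ if and only if $G$ is torsion-free.
\item[\rm (ii)] Assume $c\in[T,T]$. If $c$ lies in the normal closure of $t_1^q,\ldots,t_l^q$, then $(r)=(x^q)$. Otherwise $G$ is coherent and $\cd G=2$.
\end{enumerate}
\end{theorem}

\noindent
{\it Example.} Let $q=p$ and let $c=[\ldots[[t_1,t_2],t_3],\ldots,t_l]$ with $l>p$. Whatever positive weights are given to $x$ and $y$, the initial form of $r$ in the Zassenhaus filtration is that of $x^p$, and $r$ tends to $x^p$ as $l\to\infty$. The substitution $t_i\mapsto 1+X_i$ into $\F_p\langle\!\langle X_1,\ldots,X_l\rangle\!\rangle/(X_1^p,\ldots,X_l^p)$ kills the $t_i^p$ and sends $c$ to a series in which $X_1\cdots X_l$ occurs. Hence $\cd G=2$.

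\section{Ranks in finite quotients}

We keep the presentation $G=F/R$ with $d$ generators and $m$ relations, and we put $\Lambda=\Z_p[[G]]$. Modules are left modules, and matrices act on row vectors from the right. The Fox derivatives give an exact sequence
\begin{equation}\label{fox}
0\longrightarrow R^\ab\longrightarrow\Lambda^d\longrightarrow\Lambda\longrightarrow\Z_p\longrightarrow0,
\end{equation}
in which $w\in R$ goes to $(\partial w/\partial x_j)_j$ and the $j$-th basis vector of $\Lambda^d$ goes to $x_j-1$ (\cite{NSW}, V, \S6). The module $R^\ab$ is generated by the $r_i$, so it is the image of
\[
D=(\partial r_i/\partial x_j)\colon\Lambda^m\longrightarrow\Lambda^d.
\]
Let $U$ be an open normal subgroup. The $U$-coinvariants of the complex $\Lambda^m\to\Lambda^d\to\Lambda$ have homology $\Z_p$ in degree $0$ and $U^\ab$ in degree $1$. Counting dimensions over $\Q_p$, we find
\begin{equation}\label{excess}
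e(U)=\dim_{\Q_p}\ker\big(D\colon\Q_p[G/U]^m\to\Q_p[G/U]^d\big).
\end{equation}

The next lemma is where we need $G$ to be a pro-$p$-group.

\begin{lemma}\label{socle}
Let $V\subset G$ be open and let $a_1,\ldots,a_k\in\Lambda^s$ have linearly independent images in $\F_p[V\backslash G]^s$. Then, for every open normal subgroup $U$ of $G$ contained in $V$, the map
\[
\Q_p[V/U]^k\longrightarrow\Q_p[G/U]^s,\qquad (z_i)\longmapsto\sum z_ia_i,
\]
is injective.
\end{lemma}

\begin{proof}
The map is defined over $\Z_p$, so it suffices to prove injectivity modulo $p$. Put $P=V/U$ and $N_P=\sum_{g\in P}g$. If the kernel modulo $p$ were non-zero, it would contain a non-zero vector fixed by the $p$-group $P$. Such a vector has the form $(\alpha_iN_P)_i$ with $\alpha_i\in\F_p$. Thus $N_P$ annihilates $\sum\alpha_ia_i$ in $\F_p[G/U]^s$. This module is free over $\F_p[P]$, so $N_P$ is injective on its coinvariants $\F_p[V\backslash G]^s$. Hence $\sum\alpha_ia_i$ vanishes in $\F_p[V\backslash G]^s$, and all $\alpha_i$ are zero, a contradiction.
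\end{proof}

\begin{corollary}\label{positive}
Let $a\in\Lambda^s$ be non-zero. Then there is an open subgroup $V$ such that
\[
\dim_{\Q_p}\Q_p[G/U]\,a\ \ge\ \frac{(G:U)}{(G:V)}
\]
for all open normal subgroups $U$ of $G$ contained in $V$.
\end{corollary}

\begin{proof}
After dividing by a power of $p$, we may assume that $a\notin p\Lambda^s$. Then $a$ has non-zero image in $\F_p[V\backslash G]^s$ for some $V$, and we apply Lemma~\ref{socle} with $k=1$.
\end{proof}

\section{Proof of Theorem~\ref{crit}}\label{sub}

Suppose that $aD=0$ for some non-zero $a\in\Lambda^m$. By (\ref{excess}) and Corollary~\ref{positive}, there is an open subgroup $V$ with $e(U)\ge(G:U)/(G:V)$ for all open normal $U\subset V$. This contradicts tightness. Therefore
\begin{equation}\label{res}
0\longrightarrow\Lambda^m\stackrel{D}{\longrightarrow}\Lambda^d\longrightarrow\Lambda\longrightarrow\Z_p\longrightarrow0
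\end{equation}
is exact, which proves (i).

\medskip
Now let $H\neq 1$ be a subgroup with minimal generating set $h_1,\ldots,h_s$, and let $k\le r(H)$ be a positive integer. We have to show that $k\le s-1$. Let $P_\bullet\to\Z_p$ be a minimal free resolution by compact $\Z_p[[H]]$-modules, with $P_0=\Z_p[[H]]$, $P_1=\Z_p[[H]]^s$ and first differential given by the elements $h_j-1$. By minimality,
\[
\F_p\,\widehat\otimes_{\Z_p[[H]]}\,P_2=H_2(H,\F_p).
\]
Choose $w_1,\ldots,w_k\in P_2$ with linearly independent classes in $H_2(H,\F_p)$. Let $A$ be the $k\times s$ matrix over $\Z_p[[H]]$ whose rows are their images in $P_1$.

The sequence (\ref{res}) is also a projective resolution over $\Z_p[[H]]$. Choose a homotopy equivalence from $P_\bullet$ to it. In degree $1$ it is given by an $s\times d$ matrix $B$ over $\Lambda$. Let $E$ be the $k\times m$ matrix whose rows $a_1,\ldots,a_k\in\Lambda^m$ are the images of the $w_i$. Then
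\[
AB=ED.
\]
Computed from (\ref{res}), the group $H_2(H,\F_p)$ is a subspace of $\F_p[[H\backslash G]]^m$, because there is no term in degree $3$. Hence the $a_i$ are linearly independent in $\F_p[[H\backslash G]]^m$, and so they are linearly independent in $\F_p[V\backslash G]^m$ for some open subgroup $V\supset H$.

By tightness, we find an open normal subgroup $U$ of $G$ with
\[
U\subset V,\qquad H\not\subset U,\qquad e(U)<\tfrac12(V:U).
\]
Consider the complex
\[
\Q_p[V/U]^k\stackrel{A}{\longrightarrow}\Q_p[V/U]^s\longrightarrow\Q_p[V/U]
\]
obtained from $P_\bullet$. If $zA=0$, then $(zE)D=0$, and $z\mapsto zE$ is injective by Lemma~\ref{socle}. So the kernel of the first map has dimension at most $e(U)$. The second map has cokernel $\Q_p[V/UH]$, so its kernel has dimension $(s-1)(V:U)+(V:UH)$. Since $(V:UH)\le\frac12(V:U)$, we obtain
\[
k\,(V:U)\le e(U)+(s-1)(V:U)+(V:UH)<s\,(V:U).
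\]
Thus $r(H)\le d(H)-1$. In particular, $H^\ab$ is infinite. This proves (ii).\qed

\section{Comparison with discrete groups}

In this section we prove Theorems~\ref{complex} and~\ref{main}. We use L\"uck's approximation theorem in the following form (\cite{Lu1}; \cite{Lu2}, Chapter~13). Let $\Gamma$ be a finitely generated group, let $\Gamma_1\supset\Gamma_2\supset\cdots$ be normal subgroups of finite index with trivial intersection, and let $A$ be a $k\times s$ matrix over $\Z[\Gamma]$. Then
\begin{equation}\label{lueck}
\lim_{i\to\infty}\frac{\dim_\Q\ker\big(A\mid\Q[\Gamma/\Gamma_i]^k\big)}{(\Gamma:\Gamma_i)}=\dim_\Gamma\ker\big(A\mid\ell^2(\Gamma)^k\big),
\end{equation}
where $\dim_\Gamma$ is the von Neumann dimension. In our applications $\Gamma$ is dense in a pro-$p$-group $G$. We take $\Gamma_i=\Gamma\cap U_i$ for a decreasing basis $(U_i)$ of open normal subgroups of $G$, so that $\Gamma/\Gamma_i=G/U_i$.

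\begin{proof}[Proof of Theorem~\ref{complex}]
After collapsing a maximal tree, we may assume that $X$ is the complex of a presentation of $\Gamma$. The same presentation defines the pro-$p$-group $G$. The matrix $D$ has entries in $\Z[\Gamma]$ and is the second cellular differential of the universal covering of $X$. By (\ref{excess}) and (\ref{lueck}),
\[
\lim_{i\to\infty}\frac{e(U_i)}{(G:U_i)}=b_2^{(2)}(X)=0.
\]
So the presentation is tight, and by Theorem~\ref{crit} the group $G$ is coherent with $\cd G\le2$. Finally, $\mathrm{Hom}_\Lambda(-,M)$ transforms the resolution (\ref{res}) into the cellular cochain complex of $X$ with coefficients in $M$.
\end{proof}

For $\Gamma$ as in Theorem~\ref{main} we need the following known facts.
\begin{enumerate}
\item[(a)] The element $u$ has order $n$ in $\Gamma$. The Fox derivatives of $u^n$ give an exact sequence
\[
0\to\Z[\Gamma/C]\to\Z[\Gamma]^d\to\Z[\Gamma]\to\Z\to0
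\]
(\cite{Ly}; \cite{LyS}, IV, \S5).
\item[(b)] $b_1^{(2)}(\Gamma)=d-1-1/n$ (Dicks and Linnell \cite{DL}).
\item[(c)] If $n=1$, no non-empty proper subword of $u$ is trivial in $\Gamma$ (Weinbaum \cite{We}).
\item[(d)] If $n=1$, then $\Gamma$ is locally indicable and hence right orderable (\cite{Ho}). A non-zero element of the complex group ring of a right orderable group $\Delta$ acts injectively on $\ell^2(\Delta)$ (Linnell \cite{Li}).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\Gamma$ embeds in $G$, the element $u$ has order $n$ in $G$ as well. Put $N_C=\sum_{g\in C}g$ and $\partial u=(\partial u/\partial x_j)_j\in\Lambda^d$. Then $D=N_C\,\partial u$. Hence $R^\ab$ is the image of
\[
\psi\colon\Lambda N_C\longrightarrow\Lambda^d,\qquad b\longmapsto b\,\partial u,
\]
and $\Lambda N_C\cong\Z_p[[G/C]]$.

For large $i$ we have $U_i\cap C=1$, and then $\Q_p[G/U_i]N_C$ has dimension $(G:U_i)/n$. As in (\ref{excess}), the kernel of $\partial u$ on this space has dimension
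\[
\rk_{\Z_p}U_i^\ab-1-(d-1-1/n)(G:U_i).
\]
The subgroup $\Gamma_i$ is normal of $p$-power index in $\Gamma$, so $U_i=\Gamma_i(p)$. Therefore the rank of $U_i^\ab$ is the first Betti number of $\Gamma_i$. By (\ref{lueck}) and (b), the displayed dimension is $o((G:U_i))$. If $b\ne0$ were in the kernel of $\psi$, these kernels would contain $\Q_p[G/U_i]\,b$, contrary to Corollary~\ref{positive}. Hence $\psi$ is injective, which is (i).

\medskip
By (i) and (\ref{fox}), the exact sequence in (a) maps to an exact sequence
\[
0\to\Z_p[[G/C]]\to\Lambda^d\to\Lambda\to\Z_p\to0.
\]
For each of the three terms on the left, the induced maps from $\mathrm{Ext}^*_\Lambda(-,M)$ to $\mathrm{Ext}^*_{\Z[\Gamma]}(-,M)$ are bijective. This is clear for the free modules, and for the permutation module both sides are $H^*(C,M)$ by Shapiro's lemma. Two applications of the five lemma give (ii).

\medskip
To prove (iii), fix $i$ with $U_i\cap C=1$ and put $k=(G:U_i)$. Consider the covering of the presentation complex of $\Gamma$ which belongs to $\Gamma_i$. It has $k$ vertices, $dk$ edges and $k$ two-cells. The two-cells fall into $k/n$ classes of $n$ cells attached along the same closed path. Keeping one cell from each class, we get a finite $2$-complex $X$ with fundamental group $\Gamma_i$ and $\chi(X)=k(1-d+1/n)$. As $\Gamma_i$ is infinite, (b) gives
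\[
b_2^{(2)}(X)=\chi(X)+k\,b_1^{(2)}(\Gamma)=0.
\]
By Theorem~\ref{complex}, $U_i$ is coherent. A finitely generated subgroup $H$ of $G$ therefore has the finitely presented open subgroup $H\cap U_i$, and so $H$ is finitely presented.

\medskip
Finally, let $n=1$. Then (i) shows that $\cd G\le2$. Assume that $x_d$ occurs in $u$ and put $\delta=\partial u/\partial x_d\in\Z[\Gamma]$. This is a signed sum of initial segments of $u$, one for each occurrence of $x_d^{\pm1}$. Since $u$ is cyclically reduced, these segments have different lengths, and the empty word and $u$ do not both appear. By (c), they are distinct in $\Gamma$. Hence $\delta\ne0$. By (d) and (\ref{lueck}), the kernel of $\delta$ on $\Q_p[G/U_i]$ has dimension $o((G:U_i))$. Corollary~\ref{positive} now shows that $a\delta\neq0$ for every non-zero $a\in\Lambda$.

Let $F'\subset F$ be generated by $x_1,\ldots,x_{d-1}$ and put $K=F'\cap R$. The vector of Fox derivatives of an element of $K$ has the form $a\,\partial u$ with $a\in\Lambda$, and its last coordinate $a\delta$ is zero. So the whole vector is zero. On the other hand, (\ref{fox}) for the group $F'/K$ shows that the Fox derivatives embed $K^\ab$ into $\Z_p[[F'/K]]^{d-1}\subset\Lambda^{d-1}$. Hence $K^\ab=0$ and $K=1$, which completes the proof of (iv).
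\end{proof}

For an arbitrary word, the argument reduces the torsion-free form of Serre's question to the strong Atiyah conjecture over $\Q$. For a torsion-free group, this conjecture says that the right hand side of (\ref{lueck}) is always an integer.

\begin{corollary}
Let $r\ne1$ be a finite word, $G=F/(r)$, and let $\Delta$ be the abstract group generated by the images of the $x_j$ in $G$. If $\Delta$ is right orderable, or if $\Delta$ is torsion-free and satisfies the strong Atiyah conjecture over $\Q$, then $G$ is coherent and $\cd G\le2$.
\end{corollary}

\begin{proof}
The row $D$ has entries in $\Z[\Delta]$, and it is non-zero because $R^\ab\ne0$. Under either assumption, its kernel on $\ell^2(\Delta)$ is zero. By (\ref{lueck}) for $\Delta$ and (\ref{excess}), the presentation is tight.
\end{proof}

\section{Proof of Theorem~\ref{family}}

We use the notation of Theorem~\ref{family} and begin with assertion (i).

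\begin{proposition}\label{stag}
If $x$ has infinite order in $G$, then the presentation $G=F/(r)$ is tight.
\end{proposition}

\begin{proof}
Put $\nu=1+x+\cdots+x^{q-1}$. By the chain rule, we have in $\Lambda$
\[
\frac{\partial r}{\partial x}=\nu-\sum_{j=1}^l\alpha_j,\qquad\alpha_j=\frac{\partial c}{\partial t_j}(x_1,\ldots,x_l)\,y^j.
\]
Let $N>l$ be a power of $p$, and let $U$ be an open normal subgroup contained in the kernel of the homomorphism $G\to\Z/N\Z$ with $x\mapsto0$, $y\mapsto1$. Then $\Q_p[G/U]$ is graded by $\Z/N\Z$. The element $\nu$ has degree $0$, and $\alpha_j$ has degree $j$.

If $z=z_0+\cdots+z_{N-1}$ lies in the kernel of $D$, then
\[
z_k\,\nu=\sum_{j=1}^lz_{k-j}\,\alpha_j\qquad\text{for }l\le k<N.
\]
So each of $z_l,\ldots,z_{N-1}$ is determined by its predecessors up to an element of the kernel of $\nu$. This gives
\[
e(U)\le\frac lN\,(G:U)+\dim\ker\big(\nu\mid\Q_p[G/U]\big).
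\]
Let $h$ be the order of $x$ in $G/U$. Then $\Q_p[G/U]$ is free of rank $(G:U)/h$ over $\Q_p[x]/(x^h-1)$, and on this ring the kernel of $\nu$ has dimension at most $q-1$. Therefore
\[
\frac{e(U)}{(G:U)}\le\frac lN+\frac{q-1}h.
\]
Both $N$ and $h$ can be made arbitrarily large by shrinking $U$.
\end{proof}

If $G$ is torsion-free, then either $x$ has infinite order, or $x=1$ and $G\cong\Z_p$. In both cases $\cd G\le2$. Conversely, a group of finite cohomological dimension is torsion-free. This proves (i).

\medskip
Now assume $c\in[T,T]$, and let $T_0$ be the normal closure of $t_1^q,\ldots,t_l^q$ in $T$. The group $T_0/[T_0,T]$ is generated by the $t_i^q$, which are linearly independent in $T^\ab$. Hence $T_0\cap[T,T]=[T_0,T]$. If $c\in T_0$, then $r$ lies in $R_0=(x^q)$ and is congruent to $x^q$ modulo $[R_0,F]$. So $r$ generates $R_0$ as a normal subgroup. The other case is treated by

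\begin{proposition}\label{infinite}
If $c\in[T,T]$ and $c\notin T_0$, then $x$ has infinite order in $G$.
\end{proposition}

\begin{proof}
We construct a pro-$p$-group $P$ and elements $s_i\in P$, $i\in\Z$, almost all trivial, such that $s_0$ has infinite order and
\begin{equation}\label{rec}
s_i^q=c(s_{i+1},\ldots,s_{i+l})\qquad\text{for all }i\in\Z.
\end{equation}
This is enough. Indeed, let $N$ be a power of $p$ so large that the translates of the support by multiples of $N$ are separated by at least $l$ trivial terms. Repeating the sequence with period $N$ then preserves (\ref{rec}). Send $x$ to the resulting element of $P^{\Z/N\Z}$ and $y$ to the shift in $P^{\Z/N\Z}\rtimes\Z/N\Z$, normalized so that $x_a$ goes to $(s_{i+a})_i$. By (\ref{rec}), this defines a homomorphism on $G$, and the image of $x$ has infinite order.

\medskip
The group $B=T/T_0$ is the free pro-$p$ product of $l$ cyclic groups of order $q$, and $A=B^\ab$ is finite. By the Kurosh subgroup theorem (\cite{NSW}, IV, \S2), the open subgroup $B'=[B,B]$ is a free pro-$p$-group of finite rank, say $b$. For $0\le j\le l$ put
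\[
c_j=c(t_1,\ldots,t_j,1,\ldots,1)\in B'.
\]
Then $c_0=1$ and $c_l\ne1$. From now on, let $j$ be minimal with $c_j\ne1$.

Let $\mathfrak a$ be the augmentation ideal of the free algebra $\Q_p\langle Y_1,\ldots,Y_b\rangle$ modulo the terms of degree greater than $k$, and put $L=1+\mathfrak a$. The Magnus embedding gives a homomorphism $B'\to L$, and we choose $k$ so large that it does not kill $c_j$. Composing with the standard embedding $B\hookrightarrow (B')^A\rtimes A$, we get a continuous homomorphism
\[
\rho\colon B\longrightarrow W=L^A\rtimes A\qquad\text{with}\quad\rho(c_j)\ne1.
\]
For $e\ge0$, let $L_e\subset L$ consist of the elements whose coefficients in degree $n$ lie in $p^{-en}\Z_p$ for all $n$. Then $W$ is the increasing union of the pro-$p$-groups $W_e=L_e^A\rtimes A$. Hence $c$ can be evaluated on any $l$ elements of $W$, and the value lies in $L^A$ because $A$ is abelian. The logarithm and the exponential show that each group $(1+\mathfrak a^n)^A$, $n\ge1$, is uniquely divisible.

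Put $s_i=1$ for $i>j$ and $s_i=\rho(t_i)$ for $1\le i\le j$. For $i\ge1$ we have $s_i^q=1$, so $t_a\mapsto s_{i+a}$ defines a homomorphism $B\to W$. It sends $c_{\max(j-i,0)}$, which is trivial by the minimality of $j$, to $c(s_{i+1},\ldots,s_{i+l})$. Thus (\ref{rec}) holds for $i\ge1$. For $i=0,-1,-2,\ldots$ we define $s_i$ to be the unique $q$-th root of $c(s_{i+1},\ldots,s_{i+l})$ in $L^A$. Then (\ref{rec}) holds for all $i$. Since $s_0^q=\rho(c_j)\ne1$, the element $s_0$ has infinite order.

If $s_{i+1},\ldots,s_{i+l}$ lie in $(1+\mathfrak a^n)^A$ and $i\le 0$, then $s_i$ lies in $(1+\mathfrak a^{n+1})^A$, because $c\in[T,T]$. By induction, $s_i\in(1+\mathfrak a^{n+1})^A$ for $i\le-nl$. Hence $s_i=1$ for $i\le-kl$. The finitely many non-trivial $s_i$ lie in some $W_e$, which we take for $P$.
\end{proof}

By Propositions~\ref{stag} and~\ref{infinite} and Theorem~\ref{crit}, the group $G$ is coherent and $\cd G\le2$ if $c\notin T_0$. As $G^\ab\cong\Z/q\Z\times\Z_p$, it is not free, so $\cd G=2$. This completes the proof of Theorem~\ref{family}.\qed

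\end{document}
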